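\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\Leb}{\operatorname{Leb}}

\title[Solenoidal attractors without transversality]{Dimension and absolute continuity of solenoidal attractors without transversality}
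\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the skew products
$$T:[0,1)\times\R^d\to[0,1)\times\R^d\qquad T(x,y)=(bx \bmod 1,\,Ay+\phi(x)),$$
where $b\ge2$ is an integer, $A$ is any invertible matrix of spectral radius less than one, and $\phi$ is any absolutely continuous $\Z$-periodic function. We prove that the solenoidal attractor and the SRB measure have dimension $1+s$, where $s$ is the Lyapunov dimension of $A$ on an explicit invariant subspace $V$. If $V=\R^d$ and $b|\det A|>1$, the SRB measure is absolutely continuous. In particular, when $A$ is multiplication by a non-real number $\gamma$, the attractor either is a graph or has dimension $\min\{3,1+\frac{\log b}{\log1/|\gamma|}\}$. The formula fails for some H\"older functions of bounded variation.
\end{abstract}

\maketitle

\section{Introduction}
Solenoidal attractors are basic examples of strange attractors, and their dimension is hard to compute when the unstable leaves overlap. In this paper we compute it for all maps
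\begin{equation}\label{eq:T}
T:[0,1)\times\R^d\to[0,1)\times\R^d\qquad T(x,y)=(bx \bmod 1,\,Ay+\phi(x)),
\end{equation}
where $b\ge2$ is an integer, $A\in GL_d(\R)$ is \emph{contracting} (its spectral radius is less than one), and $\phi:\R\to\R^d$ is $\Z$-periodic and absolutely continuous. If $\mathbf B$ is a large closed ball of a norm for which $\|A\|<1$, then
$$K=K^\phi_{b,A}:=\bigcap_{n\ge0}T^n\big([0,1)\times\mathbf B\big)$$
is the \emph{solenoidal attractor} of $T$. It carries the SRB measure $\omega$, whose conditional measure on the fiber over $x$ is denoted by $m_x$ (see Sect.~\ref{sub:expr}).

\medskip{\bf Historical remarks.}
Let first $d=1$ and $A=\gamma\in(0,1)$. The maps \eqref{eq:T} are nonlinear versions of the fat baker's transformations of Alexander and Yorke \cite{AY}. For $b\gamma>1$ and generic $C^2$ functions $\phi$, Tsujii \cite{Tsujii} proved that $\omega$ is absolutely continuous, and Avila, Gou\"ezel and Tsujii \cite{AGT} studied the smoothness of the density. For real analytic $\phi$, Ren \cite{Ren1} proved that $K$ either is a graph or has dimension $\min\{2,1+\frac{\log b}{\log1/\gamma}\}$. His proof builds on Hochman's inverse theorem \cite{Hochman} and on his work with Shen on Weierstrass-type functions \cite{RS1}. The latter was extended to vector-valued functions in \cite{RS2}, and to $C^r$ functions, $r>1$, by Li, Pan, Tong and Xu \cite{LPTX}.

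For $d\ge2$, thin solenoids were studied through transversality by Bothe \cite{Bothe}, Simon \cite{Simon} and others. Two results are closest to ours. The first is our starting point. Ren \cite{Ren2} took $\R^d=\C$, $A=\gamma=|\gamma|e^{2\pi i\Delta}$ and $\phi$ real-valued and real analytic. He proved that, unless $K$ is a graph,
$$\dim_HK=\min\Big\{3,1+\frac{\log b}{\log1/|\gamma|}\Big\}\qquad\text{if }\Delta\notin\mathbb Q,$$
while for $\Delta\in\mathbb Q$ he obtained the lower bound $\min\{2,1+\frac{\log b}{\log1/|\gamma|}\}$. He also showed that, for non-constant $\phi$, a graph occurs for at most countably many $\gamma$. The second is due to Galli, Passaglia and Ulliana \cite{GPU}, who allow every contracting $A$. They assume that $\phi\in C^r$, $r>(d+3)/2$, satisfies a derivative dispersion condition, which they show to hold for almost every $\phi$. They obtain the expected dimension when $b|\det A|<1$, and a density with Sobolev regularity when $b|\det A|>1$.

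\medskip{\bf Main findings.}
We remove the assumptions of conformality, irrationality, analyticity and genericity. The only obstruction is an explicit linear one. Let $V$ be the smallest $A$-invariant subspace of $\R^d$ containing the real and imaginary parts of the vectors
\begin{equation}\label{eq:ck}
c_k=\sum_{n=0}^\infty A^n\widehat\phi(kb^n),\qquad k\in\Z\setminus b\Z,
\end{equation}
where $\widehat\phi(m)\in\C^d$ are the Fourier coefficients of $\phi$. Equivalently, $V$ is spanned by the differences of points of $K$ lying in a common fiber (Lemma~\ref{lem:V}). Let $p=\dim V$, and let $e^{-\chi_1}\ge\dots\ge e^{-\chi_p}$ be the moduli of the eigenvalues of $A|_V$, with multiplicity. The \emph{Lyapunov dimension} $s$ is defined to be $p$ if $\chi_1+\dots+\chi_p<\log b$, and otherwise
\begin{equation}\label{eq:s}
s=k+\frac{\log b-(\chi_1+\dots+\chi_k)}{\chi_{k+1}},\qquad\text{where }\ \sum_{l\le k}\chi_l<\log b\le\sum_{l\le k+1}\chi_l .
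\end{equation}

\begin{mainthm}
Let $b\ge2$ be an integer, $A\in GL_d(\R)$ contracting, and $\phi:\R\to\R^d$ an absolutely continuous $\Z$-periodic function. Then $\omega$ is exact dimensional and
$$\dim_HK=\dim_BK=\dim(\omega)=1+s.$$
For Lebesgue-a.e.\ $x$, the measure $m_x$ is exact dimensional of dimension $s$. Moreover, exactly one of the following holds:
\begin{enumerate}
\item[(i)] $V=\{0\}$, and $K$ is the graph of an absolutely continuous periodic function, which is Lipschitz, $C^r$ or real analytic whenever $\phi$ is;
\item[(ii)] $V\ne\{0\}$, $b|\det(A|_V)|\le1$, and $T$ is injective on a set of full $\omega$-measure;
\item[(iii)] $V\ne\{0\}$, $b|\det(A|_V)|>1$, and for Lebesgue-a.e.\ $x$ the measure $m_x$ is absolutely continuous with respect to the Lebesgue measure on a translate of $V$.
\end{enumerate}
\end{mainthm}

For the maps of \cite{Ren2} this reads as follows.

\begin{corollary}\label{cor:complex}
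Let $\R^d=\C$, let $A$ be multiplication by $\gamma$ with $0<|\gamma|<1$, and let $\phi$ be real-valued, $\Z$-periodic and absolutely continuous. Then exactly one of the following holds:
\begin{enumerate}
\item[(i)] $K$ is a graph;
\item[(ii)] $\gamma\notin\R$ and $\dim_HK=\min\{3,1+\frac{\log b}{\log1/|\gamma|}\}$;
\item[(iii)] $\gamma\in\R$ and $\dim_HK=\min\{2,1+\frac{\log b}{\log1/|\gamma|}\}$.
\end{enumerate}
The measure $\omega$ is absolutely continuous on $[0,1)\times\C$ in case (ii) if $b|\gamma|^2>1$, and on $[0,1)\times\R$ in case (iii) if $b|\gamma|>1$. For given $b$ and non-constant $\phi$, case (i) occurs for only finitely many $\gamma$.
\end{corollary}

To our knowledge, the absolute continuity is new even for $d=1$ and analytic $\phi$. As another example, take the Smale--Williams function $\phi(x)=(\cos2\pi x,\sin2\pi x)$. Then $c_1=\frac12(1,-i)$, so $V=\R^2$ for every $A$. For $b=3$ and $A=\lambda I$ we get absolute continuity for all $\lambda\in(\sqrt{1/3},1)$, where \cite{GPU} gives $\lambda\in(\sqrt{2/3},1)$.

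The hypothesis on $\phi$ cannot be replaced by bounded variation together with H\"older continuity of any exponent less than one (Proposition~\ref{prop:example}). We do not study the regularity of the density. In the critical case $b|\det A|=1$ we determine the dimension, but we do not decide whether $\omega$ can be absolutely continuous.

\medskip{\bf Organization.}
In Sect.~\ref{sec:main} we state Theorems A and B and deduce the Main Theorem. Sect.~\ref{sec:entropy} contains the facts on entropy that we use. In Sect.~\ref{sec:sep} we construct pairs of orbits from overlaps, and in Sect.~\ref{sec:growth} we turn them into an entropy growth theorem. Theorems A and B are proved in Sects.~\ref{sec:A} and~\ref{sec:B}.

\section{Theorems A, B and proof of Main Theorem}\label{sec:main}

\subsection{Expression of $K$}\label{sub:expr}
We use the symbolic description of \cite[Sect.~2]{Tsujii}. Let $\varLambda=\{0,\dots,b-1\}$, $\varLambda^\#=\bigcup_{n\ge1}\varLambda^n$ and $\Sigma=\varLambda^{\Z_+}$, and let $\nu$ be the uniform Bernoulli measure on $\Sigma$. Write $\bj_n=j_1\dots j_n$ and $0_\infty=00\dots$. For $x\in\R$, $\bw\in\varLambda^n$ and $\bj\in\varLambda^\#\cup\Sigma$, put
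$$\bw(x)=\frac{x+w_1+w_2b+\dots+w_nb^{n-1}}{b^n},\qquad S(x,\bj)=S^\phi(x,\bj)=\sum_{n=1}^{|\bj|}A^{n-1}\phi(\bj_n(x)).$$
For $x\in[0,1)$ and $\bw\in\varLambda^n$ we have $T^n(\bw(x),y)=(x,S(x,\bw)+A^ny)$ and
\begin{equation}\label{eq:cocycle}
S(x,\bw\bi)=S(x,\bw)+A^nS(\bw(x),\bi).
\end{equation}
Identifying $\bj\in\Sigma$ with the $b$-adic integer $\sum j_nb^{n-1}$, we also have
\begin{equation}\label{eq:odometer}
S(x+1,\bj)=S(x,\bj+1).
\end{equation}

Let $\Omega=[0,1)\times\Sigma$, $\PP=\Leb\times\nu$ and $G(x,\bj)=(x,S(x,\bj))$. Then $K=G(\Omega)$, $\omega=G\PP$, and $m_x$ is the image of $\nu$ under $S(x,\cdot)$. The map
$$\tau:\Omega\to\Omega\qquad\tau(x,\bj)=\big((x+j_1)/b,\ j_2j_3\dots\big)$$
preserves $\PP$ and is isomorphic to a two-sided Bernoulli shift. By \eqref{eq:cocycle},
\begin{equation}\label{eq:factor}
T^n\big(G\circ\tau^n+(0,y)\big)=G+(0,A^ny)\qquad\forall\,y\in\R^d.
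\end{equation}
In particular $\omega$ is $T$-invariant and mixing. Every function $S(\cdot,\bj)$ is absolutely continuous on $[0,1]$, with
\begin{equation}\label{eq:deriv}
S'(x,\bj)=\sum_{n\ge1}\Big(\frac Ab\Big)^{n-1}\frac{\phi'(\bj_n(x))}b,\qquad\int_0^1|S'(x,\bj)|\,dx\le\|\phi'\|_{L^1}\sum_{n\ge0}\|A^n\|.
\end{equation}

Fourier criteria like the following one go back to \cite{KMY}; see also \cite{RS2}.

\begin{lemma}\label{lem:V}
Let $W(x)=\int S(x,\bj)\,d\nu(\bj)$ and $\phi_0(x)=\phi(x)-W(bx)+AW(x)$. Then $W$ is $\Z$-periodic and absolutely continuous, and it is Lipschitz, $C^r$ or real analytic whenever $\phi$ is. The function $\phi_0$ takes values in $V$, and
$$S^\phi(x,\bj)=W(x)+S^{\phi_0}(x,\bj)\qquad\forall\,\bj\in\Sigma.$$
Finally, $V$ is spanned by the vectors $S(x,\bi)-S(x,\bj)$ with $x\in[0,1)$ and $\bi,\bj\in\Sigma$.
\end{lemma}
\begin{proof}
Periodicity follows from \eqref{eq:odometer}. The regularity is read off the series, since the maps $x\mapsto\bj_n(x)$ are affine contractions which preserve every complex strip around $\R$. The formula for $S^\phi$ follows by telescoping. We have $\widehat W(m)=\sum_{n\ge1}A^{n-1}\widehat\phi(b^nm)$, so $\widehat\phi_0(k)=c_k$ for $k\notin b\Z$ and $\widehat\phi_0(k)=0$ for $k\in b\Z$. Hence $V$ is the smallest invariant subspace containing the range of $\phi_0$.

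Let $V'$ be the span of the differences. They are differences of values of $S^{\phi_0}$, so $V'\subset V$. By \eqref{eq:cocycle}, $V'$ is invariant. It contains the values of $S^{\phi_0}=S-W$, hence those of $\phi_0$, by \eqref{eq:cocycle} with $n=1$. So $V'=V$.
\end{proof}

\begin{definition}
The function $\phi$ is \emph{non-degenerate} (for $b$ and $A$) if $V=\R^d$.
\end{definition}

By Lemma~\ref{lem:V}, the function $\phi_0:\R\to V$ is non-degenerate for $A|_V$. Also, if $\phi$ is non-degenerate and $U$ is an invariant subspace, then the projection of $\phi$ to $\R^d/U$ is non-degenerate for the induced map.

\subsection{Theorems A and B}
In both statements $d\ge1$, and $\phi$ is absolutely continuous and non-degenerate.

\begin{thmA}
\begin{enumerate}
\item If $b|\det A|\le1$, there is a Borel function $J$ such that $j_1=J(G(x,\bj))$ for $\PP$-a.e.\ $(x,\bj)$.
\item If $b|\det A|>1$, then $\omega$ is absolutely continuous.
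\end{enumerate}
\end{thmA}

\begin{thmB}
For every $t\in(0,s)$ there are Borel sets $\Omega_N\subset\Omega$ with $\PP(\bigcup_N\Omega_N)=1$, and constants $C_N$, such that for all $x\in[0,1)$, $y\in\R^d$ and $r>0$,
$$\nu\big\{\bj:\ (x,\bj)\in\Omega_N,\ |S(x,\bj)-y|\le r\big\}\le C_Nr^t.$$
\end{thmB}

{\bf Explanations of Theorem A.}
If $j_1$ is not determined by $G$, then exponentially many words $\bw\in\varLambda^n$ give nearly the same value $S(x,\bw)$. The points $\bw(x)$ are $b^{-n}$-separated, and attaching different tails to $\bw$ detects $\bw(x)$. This last idea comes from \cite{RS1,Ren1}, where it is combined with exponential separation and the inverse theorem. We use neither of these. Instead we follow two such words backwards along a common tail until their vertical distance has order one, in the spirit of the drift argument of Benoist and Quint \cite{BQ}. This gives a non-zero vertical period of all bounded functions that are measurable with respect to the tail $\sigma$-algebra of $T$. Such periods are essential values of a cocycle, in the sense of Schmidt \cite{Schmidt}. They form an invariant subspace along which the entropy is maximal, and we conclude by induction on $d$.

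The argument still works when $S'$ is added as a further coordinate. For $b|\det A|>1$ it then shows that the tangent vectors of the unstable curves through a typical point span $\R^{1+d}$. Absolute continuity follows from a theorem of De Philippis and Rindler \cite{DR}, whose planar case goes back to Alberti \cite{Alberti}.

\subsection{Proof of Main Theorem}
\begin{proof}[Proof of the Main Theorem]
Assertion (i) is contained in Lemma~\ref{lem:V}. If $V\neq\{0\}$, we apply Theorem A to $\phi_0$ and $A|_V$. Since $S^\phi=W+S^{\phi_0}$, this gives (iii), and in case (ii) it gives $j_1=J\circ G$ almost surely for some $J$. Then $T$ is injective on the set $\{(x,y):\fl{bx}=J(T(x,y))\}$, which has full measure by \eqref{eq:factor}.

The upper bound is the usual covering argument. By \eqref{eq:cocycle} and Lemma~\ref{lem:V}, there is a ball $\mathbf B_V$ of $V$ such that
$$S(x,\bw\bi)\in S(x,\bw0_\infty)+A^n\mathbf B_V\qquad\forall\,n\ge0,\ \bw\in\varLambda^n,\ \bi\in\Sigma.$$
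By \eqref{eq:deriv}, the graph of $S(\cdot,\bw0_\infty)$ has uniformly bounded length, so it is covered by $O(1/r)$ balls of radius $r<1$. Taking $n=0$ gives $\overline\dim_BK\le1+p$. In the case \eqref{eq:s}, take $r=e^{-n\chi_{k+1}}$. The ellipsoid $A^n\mathbf B_V$ has semi-axes $e^{-n\chi_l+o(n)}$, so it is covered by $e^{o(n)}\prod_{l\le k}e^{n(\chi_{k+1}-\chi_l)}$ balls of radius $r$. Multiplying by $b^n$ gives $r^{-s-o(1)}$. Thus in all cases $\overline\dim_BK\le1+s$, and each fiber of $K$ has upper box dimension at most $s$.

For the lower bound we may assume $V\ne\{0\}$, since $\omega$ projects to Lebesgue measure. Fix $t\in(0,s)$. The estimate of Theorem B is uniform in $y$, so it passes from $\phi_0$ to $\phi$. Integrating it in $x$ shows that $G(\PP|_{\Omega_N})$ gives mass at most $2C_Nr^{1+t}$ to each ball of radius $r$. Hence every Borel set of positive $\omega$-measure has Hausdorff dimension at least $1+t$. Equivalently, the lower local dimension of $\omega$ is at least $1+t$ almost everywhere. The upper local dimension is almost everywhere at most $\overline\dim_BK$; see \cite[Chapter 10]{Falconer} for both facts. Letting $t\to s$ proves the assertions on $K$ and $\omega$. The same argument in a fiber gives the assertion on $m_x$.
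\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:complex}]
If $\gamma\notin\R$, the only invariant subspaces are $\{0\}$ and $\C$. If $\gamma\in\R$, then $S$ is real, so $V$ is $\{0\}$ or $\R$. The Main Theorem now gives everything except the last assertion. If $V=\{0\}$, then $\phi(x)=W(bx)-\gamma W(x)$. In terms of scalar Fourier coefficients, this implies $\sum_{n\ge0}\gamma^n\widehat\phi(kb^n)=0$ for all $k\notin b\Z$. For non-constant $\phi$, one of these power series in $\gamma$ is not identically zero. Its radius of convergence is at least $b$, because $\widehat\phi(m)=O(1/|m|)$. So it has finitely many zeros in the unit disc.
\end{proof}

\subsection{An example}
The definitions of $K$ and $\omega$ make sense for every continuous periodic $\phi$, but the dichotomy does not hold in that generality.

\begin{proposition}\label{prop:example}
For every $\theta\in(0,1)$ there are $b$ and a real $\Z$-periodic $\theta$-H\"older function $\phi$ of bounded variation with the following property. For $d=1$ and every $A=\gamma\in(0,\frac1{b-1})$, the set $K$ is not a graph, and
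$$\overline\dim_BK\le1+\frac{\log(b-1)}{\log1/\gamma}<\min\Big\{2,1+\frac{\log b}{\log1/\gamma}\Big\}.$$
In particular, $\omega$ is singular for $\frac1b<\gamma<\frac1{b-1}$.
\end{proposition}
\begin{proof}
Take $b\ge4$ with $\log(b-2)/\log b\ge\theta$. Let $c$ be the distribution function of $\sum_{n\ge1}a_nb^{-n}$, where the $a_n$ are independent and uniform on $\varLambda\setminus\{1,2\}$. It is monotone and $\theta$-H\"older. Put $\phi=c(1-c)$ on $[0,1]$ and extend periodically. Since $S(0,0_\infty)=0<\phi(1/b)\le S(0,10_\infty)$, the set $K$ is not a graph.

For $x\in[0,1]$ and $k\in\varLambda$, the value $c((x+k)/b)$ depends only on $k$ and $c(x)$, and it is the same for $k=1$ and $k=2$. So $c(\bw(x))$ does not change when a symbol $2$ of $\bw$ is replaced by $1$. Hence there are at most $(b-1)^n$ distinct functions $S(\cdot,\bw)$ on $[0,1]$ with $\bw\in\varLambda^n$. Their graphs have uniformly bounded length, and $K$ lies within $O(\gamma^n)$ of their union. So $K$ is covered by $O((b-1)^n\gamma^{-n})$ balls of radius $\gamma^n$.
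\end{proof}

\section{Projection entropy}\label{sec:entropy}
We write $H(\xi\mid\eta)$ for conditional Shannon entropy, and $H(\eps)=-\eps\log\eps-(1-\eps)\log(1-\eps)$. For a vector $y$, let $\fl y$ be its coordinatewise integer part.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item If $X,X'$ are random vectors with $\EE|X-X'|\le R$, then $H(\fl X\mid\fl{X'})$ is bounded by a constant depending only on $R$ and the dimension.
\item Suppose that the laws of $(\xi,\eta)$ and $(\xi',\eta')$ are at total variation distance at most $\eps\le1/2$. If in each pair the first variable takes at most $M$ values once the second is known, then
$$|H(\xi\mid\eta)-H(\xi'\mid\eta')|\le H(\eps)+\eps\log M.$$
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The integer vector $\fl X-\fl{X'}$ has bounded first moment, hence bounded entropy.

(2) Couple the pairs so that they agree on an event $I$ of probability at least $1-\eps$. Both entropies are at least $\PP(I)$ times their common value conditioned on $I$. Both exceed this number by at most $H(\eps)+\eps\log M$.
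\end{proof}

Part (1) accounts for the $O(1)$ terms below, and we use it without further reference.

In order to treat $S$ and $S'$ together we need a larger class of maps. A \emph{system} is a pair $(B,\Phi)$, where $B$ is a contracting automorphism of a finite-dimensional real vector space $Y$, and $\Phi:\R\to Y$ is a $\Z$-periodic Borel function, integrable on $[0,1]$. We allow $Y=\{0\}$. We define $T$, $S=S^\Phi$ and $G$ as before. The series for $S$ converges a.e.\ and in $L^1(\PP)$, and \eqref{eq:cocycle} and \eqref{eq:factor} hold almost surely. Regard $x$, $\bj$ and $S$ as random variables on $(\Omega,\PP)$, fix a basis of $Y$, and put
$$h(\Phi)=\log b-H(j_1\mid x,S),\qquad\kappa(B)=-\log|\det B|,\qquad Q_n=\fl{B^{-n}S}.$$
Thus $\log b-h(\Phi)$ is Ruelle's folding entropy \cite{Ruelle}, and $h(\Phi)$ is the analogue of the projection entropy of Feng and Hu \cite{FH}. Clearly $h$ does not increase when we pass to the quotient by an invariant subspace.

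\begin{lemma}\label{lem:h}
For every system:
\begin{enumerate}
\item $H(\bj_n\mid x,S)=n(\log b-h(\Phi))$;
\item $\frac1nH(Q_n\mid x)\to h(\Phi)$;
\item $h(\Phi)\le\kappa(B)$;
\item if $h(\Phi)=0$, then $S(x,\cdot)$ is $\nu$-a.e.\ constant for a.e.\ $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $F=H(j_1\mid x,S)$. By \eqref{eq:cocycle}, the variables $(x,\bj_k,S)$ and $G\circ\tau^k$ determine each other. So $H(j_{k+1}\mid x,\bj_k,S)=F$, and the chain rule gives (1).

Since $B^{-n}S=B^{-n}S(x,\bj_n)+S\circ\tau^n$, we have $H(Q_n\mid x,\bj_n)=O(1)$. Therefore
$$H(Q_n\mid x)=n\log b-\sum_{k=0}^{n-1}H(j_{k+1}\mid x,\bj_k,Q_n)+O(1).$$
Each term of the sum is at least $F$. Given $\eps>0$, choose a finite partition $\mathcal Q$ of $Y$, whose boundaries are null for the law of $S$, such that $H(j_1\mid x,\mathcal Q(S))<F+\eps$. The data $(x,\bj_k,Q_n)$ determine $\bj_k(x)$, and they determine $S\circ\tau^k$ up to an error $O(\|B^{n-k}\|)$. Hence they predict $\mathcal Q(S\circ\tau^k)$ with an error probability that tends to zero as $n-k\to\infty$. By Lemma~\ref{lem:basic}(2), the $k$-th term is at most $F+2\eps$ when $n-k$ is large. This proves (2).

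Given $Q_0$, the variable $Q_n$ takes $O(|\det B|^{-n})$ values, and $H(Q_0)<\infty$. This gives (3). If $h(\Phi)=0$, then $\bj$ is independent of $(x,S)$ by (1). So, given $x$, the variable $S(x,\bj)$ is independent of $\bj$, which gives (4).
\end{proof}

\section{Separation}\label{sec:sep}
We begin with the only consequence of $V\neq\{0\}$ that we need.

\begin{lemma}\label{lem:slope}
Let $\phi$ be absolutely continuous with $V\ne\{0\}$. Then for a.e.\ $x$ the function $S'(x,\cdot)$ is not $\nu$-a.e.\ constant.
\end{lemma}
\begin{proof}
Let $X$ be the set of $x$ for which it is a.e.\ constant. By \eqref{eq:deriv}, up to a null set, $x\in X$ implies $(x+k)/b\in X$ for every $k\in\varLambda$. By ergodicity of $x\mapsto bx$, the set $X$ is null or conull. Suppose that it is conull. Then $S'(x,\bj)=W'(x)$ almost surely. So $S^{\phi_0}(\cdot,\bj)=S(\cdot,\bj)-W$ is constant on $[0,1]$ for a.e.\ $\bj$, and by continuity for every $\bj$. Now \eqref{eq:odometer} gives $S^{\phi_0}(0,\bj)=S^{\phi_0}(0,\bj+1)$. As the integers are dense in $\Sigma$, the function $S^{\phi_0}$ is constant. Thus $V=\{0\}$, a contradiction.
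\end{proof}

In the rest of this section we make the following assumption.
\begin{enumerate}
\item[(S)] $B=A\oplus D$ and $\Phi=(\phi,\psi)$, where $\phi$ is absolutely continuous with $V\ne\{0\}$ and $(D,\psi)$ is a system. Moreover $h(\Phi)<\log b$.
\end{enumerate}
Fix an integer $L\ge1$ with $\|B^L\|\le1/b$. Given $n$, write $\bj=\bw\bi$ with $\bw\in\varLambda^n$, and put $u=\bw(x)$. Then $u$ is uniform on $[0,1)$ and independent of $\bi$.

\begin{lemma}\label{lem:sep}
Under (S) there is $c>0$ such that, for all large $n$,
$$H(Q_{n+Ln}\mid x,\bi,Q_n)\ge cn.$$
\end{lemma}
\begin{proof}
Let $F=\log b-h(\Phi)>0$. Let $\vec\bi=(\bi^1,\dots,\bi^N)$ consist of independent copies of $\bi$, independent of $(x,\bw)$. Define
$$\Psi_{\vec\bi}(u)=\big(S^\phi(u,\bi^a)-S^\phi(u,\bi^1)\big)_{2\le a\le N}.$$
By Lemma~\ref{lem:slope} and dominated convergence, the probability that $\Psi_{\vec\bi}'(u)=0$ tends to zero as $N\to\infty$. Fix $N$ such that it is less than $F/(2\log b)$. We claim that
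\begin{equation}\label{eq:recover}
\limsup_{n\to\infty}\frac1nH\big(\fl{b^nu}\ \big|\ \vec\bi,\fl{b^n\Psi_{\vec\bi}(u)}\big)<\frac F2.
\end{equation}
Fix $\vec\bi$ and write $\Psi=\Psi_{\vec\bi}$. For an integer $r\ge1$, let $X_r$ be the set of $u$ such that $|\Psi(u')-\Psi(u)|\ge|u'-u|/r$ whenever $u'\in[0,1]$ and $|u'-u|<1/r$. These closed sets increase, and their union contains every point where $\Psi'$ exists and is non-zero. On $X_r$, the value $\fl{b^n\Psi(u)}$ leaves only $O_r(1)$ possibilities for $\fl{b^nu}$. Therefore
$$H\big(\fl{b^nu}\mid\fl{b^n\Psi(u)}\big)\le O_r(1)+(1-\Leb X_r)\,n\log b.$$
Divide by $n$, and let $n\to\infty$ and then $r\to\infty$. The upper limit is at most $\Leb\{\Psi'=0\}\log b$. Since the normalized entropies are bounded by $\log b$, integrating over $\vec\bi$ gives \eqref{eq:recover}.

Put $P=\fl{B^{-n}S(x,\bw)}$ and $Q^a=Q_{n+Ln}(x,\bw\bi^a)$. The variable $Q^a$ determines
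$$B^{-n}S(x,\bw\bi^a)=B^{-n}S(x,\bw)+S(u,\bi^a)$$
up to $O(b^{-n})$. Taking differences, $Q^1,\dots,Q^N$ determine $\Psi_{\vec\bi}(u)$ up to $O(b^{-n})$. Since $\fl{b^nu}$ determines $\bw$, \eqref{eq:recover} gives
$$H(\bw\mid\vec\bi,Q^1,\dots,Q^N)\le Fn/2\qquad\text{for large }n.$$
On the other hand $H(P\mid Q_n)$ and $H(Q_n\mid P)$ are $O(1)$. By Lemma~\ref{lem:h}(1) and independence,
\begin{align*}
Fn=H(\bw\mid x,S)&\le H(\bw\mid x,P)+O(1)=H(\bw\mid x,P,\vec\bi)+O(1)\\
&\le\sum_{a=1}^NH(Q^a\mid x,P,\bi^a)+H(\bw\mid\vec\bi,Q^1,\dots,Q^N)+O(1)\\
&\le N\,H(Q_{n+Ln}\mid x,\bi,Q_n)+Fn/2+O(1).
\end{align*}
So $c=F/(3N)$ works.
\end{proof}

The next proposition produces pairs of nearby points whose orbits merge after a vertical shift of order one.

\begin{proposition}\label{prop:pairs}
Under (S) there is $R>0$ with the following property. For every $k_0$ there are an integer $q$, random points $\xi,\xi'\in\Omega$ and a random vector $v\in Y$ such that:
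\begin{enumerate}
\item $\xi$ and $\xi'$ both have law $\PP$; their second coordinates are equal, and their first coordinates differ by at most $b^{-k_0}$;
\item $|v|\le R$ and $\EE|v|\ge1$;
\item almost surely, $T^q\big(G(\xi)+(0,y)\big)=T^q\big(G(\xi')+(0,y+v)\big)$ for all $y\in Y$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $C_0$ be the constant of Lemma~\ref{lem:basic}(1) for mean distance $1$. Fix an integer $m>LC_0/c$, and let $n$ be a large multiple of $m$. By Lemma~\ref{lem:sep} and the chain rule,
$$cn\le\sum_{k\in\{0,m,\dots,Ln-m\}}H(Q_{n+k+m}\mid x,\bi,Q_{n+k}).$$
There are $Ln/m$ terms, and each is $O_m(1)$. So for $n$ large enough there is $k\ge k_0$ whose term exceeds $C_0$. Put $q=n+k+m$ and $\mathcal G=\sigma(x,\bi,Q_{n+k})$.

Let $\bw'$ be a copy of $\bw$ which is conditionally independent of $\bw$ given $\mathcal G$. Then $(x,\bw'\bi)$ has law $\PP$, and it has the same value of $Q_{n+k}$ as $(x,\bw\bi)$. Define
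$$\xi=\tau^q(x,\bw\bi),\qquad\xi'=\tau^q(x,\bw'\bi),\qquad v=B^{-q}\big(S(x,\bw\bi)-S(x,\bw'\bi)\big).$$
The first coordinates of $\xi$ and $\xi'$ are $\bi_{k+m}(\bw(x))$ and $\bi_{k+m}(\bw'(x))$, so (1) holds. Property (3) follows from \eqref{eq:factor}. Since the values of $Q_{n+k}$ agree, $|v|\le R:=\|B^{-m}\|\sqrt{\dim Y}$. Finally, if $\EE|v|<1$, then
$$H(Q_q\mid\mathcal G)=H(Q_q\mid\mathcal G,\bw')\le H\big(Q_q(x,\bw\bi)\mid Q_q(x,\bw'\bi)\big)\le C_0,$$
contrary to the choice of $k$.
\end{proof}

\section{The entropy growth theorem}\label{sec:growth}
This section is devoted to the following result. We write $h(\phi,\psi)$ for the entropy of the system $(A\oplus D,(\phi,\psi))$.

\begin{theorem}\label{thm:growth}
Let $\phi$ be absolutely continuous and non-degenerate, and let $(D,\psi)$ be a system such that the spectral radius of $D$ is less than $1/b$. If $h(\phi,\psi)<\log b$, then
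$$h(\phi,\psi)\ge h(\psi)+\kappa(A).$$
\end{theorem}

\subsection{Periods of tail functions}
Let $(B,\Phi)$ be a system, and equip $[0,1)\times Y$ with Lebesgue measure. Images and preimages of null sets under $T$ are null.

\begin{definition}
A function $f\in L^\infty([0,1)\times Y)$ is a \emph{tail function} if for every $n$ there is $f_n\in L^\infty$ with $f=f_n\circ T^n$ a.e. We let $E=E(\Phi)$ be the set of $v\in Y$ such that $f(x,y+v)=f(x,y)$ a.e.\ for every tail function $f$.
\end{definition}

Let $Z$ be uniform on the unit cube of $Y$ and independent of $(x,\bj)$. The second part of the next lemma is the argument of Lin's criterion for exactness \cite{Lin}.

\begin{lemma}\label{lem:E}
The set $E$ is a $B$-invariant linear subspace. For $v\in E$, the total variation distance between the laws of $(x,B^{-n}S+Z)$ and $(x,B^{-n}S+Z+v)$ tends to zero as $n\to\infty$.
\end{lemma}
\begin{proof}
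Clearly $E$ is a closed subgroup. If $f$ is a tail function, so is $f\circ T$, and $f\circ T$ has period $v$ if and only if $f$ has period $Bv$. Hence $BE\subset E$. The identity component $E_0$ of $E$ is a subspace with $BE_0=E_0$, and it is open in $E$. For $v\in E$ we have $B^nv\to0$, so $B^nv\in E_0$ for large $n$, and thus $v\in E_0$.

Let $\mu_v$ be the law of $(x,S+Z+v)$, which is absolutely continuous. By \eqref{eq:factor}, $T^n\mu_v$ is the law of $(x,S+B^n(Z+v))$. So the distance in question is the distance between $T^n\mu_v$ and $T^n\mu_0$. It is non-increasing in $n$, and it equals $\int g_n\circ T^n\,d(\mu_v-\mu_0)$ for some indicator function $g_n$. Let $f$ be a weak-$*$ limit point of $g_n\circ T^n$ in $L^\infty$. The spaces $\{g\circ T^k:g\in L^\infty\}$ decrease with $k$. They are weak-$*$ closed, since the $k$-th one is the fixed space of the measure-preserving map that permutes cyclically the $b^k$ points of each fiber of $T^k$. So $f$ is a tail function, and the distances converge to $\int f\,d(\mu_v-\mu_0)=0$.
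\end{proof}

\begin{lemma}\label{lem:nonzero}
Under (S) we have $E\ne\{0\}$.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{prop:pairs} with $k_0\to\infty$. Along a subsequence, the laws of $(\xi,v)$ converge weakly to a measure $\lambda$ on the compact space $[0,1]\times\Sigma\times\{|v|\le R\}$. Its first marginal is $\PP$, and $\int|v|\,d\lambda\ge1$. Choose $v_0\ne0$ in the support of its second marginal. We show that $v_0\in E$.

It suffices to treat the functions $f$ obtained by convolving a tail function, in the variable $y$, with a smooth compactly supported kernel. Such an $f$ is bounded and uniformly Lipschitz in $y$. Since $T^n$ is affine on each fiber with linear part $B^n$, there is a conull set $X_0\subset[0,1)$ such that
\begin{equation}\label{eq:tail}
f(u,y)=f(u',y')\qquad\text{whenever }u,u'\in X_0\text{ and }T^n(u,y)=T^n(u',y')\text{ for some }n.
\end{equation}
Put $\Delta_v(u)=\sup_y|f(u,y+v)-f(u,y)|$. If $u,u'\in X_0$ and $b^n(u-u')\in\Z$, then $f(u',\cdot)$ is a translate of $f(u,\cdot)$ by \eqref{eq:tail}, so $\Delta_v(u)=\Delta_v(u')$. Thus $u\mapsto\Delta_v(u)$ is invariant under a dense group of rotations, and it is a.e.\ equal to a constant $\Delta_v$. By uniform Lipschitz continuity in $v$, for a.e.\ $u$ we have $\Delta_v(u)=\Delta_v$ for all $v$, and $\Delta_v$ is continuous in $v$.

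Define $g(\xi,y)=f(G(\xi)+(0,y))$. By \eqref{eq:tail}, the pairs of Proposition~\ref{prop:pairs} satisfy $g(\xi,y)=g(\xi',y+v)$ almost surely. Fix $y$ and $\delta>0$. There is a continuous function $\tilde g$ on $[0,1]\times\Sigma\times\{|y'-y|\le R\}$ with
$$\int\sup_{|y'-y|\le R}|g(\xi,y')-\tilde g(\xi,y')|\,d\PP(\xi)\le\delta.$$
Both $\xi$ and $\xi'$ have law $\PP$, so $\EE|\tilde g(\xi,y)-\tilde g(\xi',y+v)|\le2\delta$. The distance between $\xi$ and $\xi'$ tends to zero. Passing to the limit and returning to $g$, we obtain
$$\int|g(\xi,y)-g(\xi,y+v)|\,d\lambda(\xi,v)\le4\delta.$$
Let $\delta\to0$, and let $y$ run over a countable dense set. For $\lambda$-a.e.\ $(\xi,v)$, the function $g(\xi,\cdot)$ has period $v$, so $\Delta_v=0$. By continuity $\Delta_{v_0}=0$, as required.
\end{proof}

\subsection{Entropy along the periods}
\begin{lemma}\label{lem:saturate}
Let $(B,\Phi)$ be a system and $(\bar B,\bar\Phi)$ its quotient by $E$. Then
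$$h(\Phi)\ge h(\bar\Phi)+\kappa(B|_E).$$
\end{lemma}
\begin{proof}
Choose a basis of $Y$ whose first vectors span $E$. Write $y=(y_E,\bar y)$, and use bars for objects of the quotient system. The $O(1)$ terms in this proof are independent of $m$ and $n$.

Fix $m$, and let $\zeta$ be an independent vector, uniform on the image under $B^{-m}$ of the unit ball of $E$. Put
$$X=B^{-(n+m)}S+Z,\qquad X'=X+\zeta.$$
By Lemma~\ref{lem:E} and dominated convergence, the distance between the laws of $(x,X)$ and $(x,X')$ tends to zero as $n\to\infty$. Given $\fl{B^my}$, there are $O_m(1)$ possible values of $\fl y$. So Lemma~\ref{lem:basic}(2) gives
\begin{equation}\label{eq:compare}
H(\fl X\mid x,\fl{B^mX})-H(\fl{X'}\mid x,\fl{B^mX'})\to0\qquad(n\to\infty).
\end{equation}
Both $B^mX$ and $B^mX'$ are within $O(1)$ of $B^{-n}S$, and $H(Q_n\mid Q_{n+m})=O(1)$. Hence the first entropy in \eqref{eq:compare} is at most
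$$H(Q_{n+m}\mid x)-H(Q_n\mid x)+O(1).$$
Also $H(\fl{B^mX'}\mid x,\bj_n)=O(1)$, so the second entropy is at least
$$H(\fl{X'}\mid x,\bj_n)-O(1)\ge H(\fl{\bar X}\mid x,\bj_n)+H(\fl{X_E+\zeta}\mid x,\bj_n,X)-O(1).$$
By \eqref{eq:cocycle}, $\bar X$ is the sum of $\bar B^{-m}\bar S\circ\tau^n$, of $\bar Z$, and of a function of $(x,\bj_n)$. So the first term on the right is $H(\bar Q_m\mid x)+O(1)$. The second is at least $m\kappa(B|_E)-O(1)$, because $\zeta$ gives mass $O(e^{-m\kappa(B|_E)})$ to each unit cube of $E$. Therefore
$$\liminf_{n\to\infty}\big(H(Q_{n+m}\mid x)-H(Q_n\mid x)\big)\ge H(\bar Q_m\mid x)+m\kappa(B|_E)-O(1).$$
By Lemma~\ref{lem:h}(2), the left side is at most $mh(\Phi)$. Divide by $m$ and let $m\to\infty$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:growth}}
\begin{proof}
We use induction on $d$; the case $d=0$ is trivial. Let $d\ge1$, $B=A\oplus D$ and $\Phi=(\phi,\psi)$. Then (S) holds, so $E\ne\{0\}$ by Lemma~\ref{lem:nonzero}. By Lemma~\ref{lem:saturate}, $\kappa(B|_E)\le h(\Phi)<\log b$. Every eigenvalue of $B|_E$ thus has modulus at least $|\det(B|_E)|>1/b$, so it is not an eigenvalue of $D$. Hence $E\subset\R^d\times\{0\}$.

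The quotient system is therefore $(\bar A\oplus D,(\bar\phi,\psi))$, where $\bar\phi$ is non-degenerate on $\R^d/E$, and $h(\bar\phi,\psi)\le h(\Phi)<\log b$. By Lemma~\ref{lem:saturate} and the induction hypothesis,
$$h(\Phi)\ge h(\bar\phi,\psi)+\kappa(A|_E)\ge h(\psi)+\kappa(\bar A)+\kappa(A|_E)=h(\psi)+\kappa(A).\qedhere$$
\end{proof}

\section{The proof of Theorem A}\label{sec:A}

\subsection{The case $b|\det A|\le1$}
Here $\kappa(A)\ge\log b$. If $h(\phi)<\log b$, then Theorem~\ref{thm:growth}, with $\psi$ taking values in the zero space, gives $h(\phi)\ge\kappa(A)\ge\log b$. This is absurd. So $H(j_1\mid x,S)=0$, which is part (1).

\subsection{Tangent directions}
From now on $b|\det A|>1$. By Lemma~\ref{lem:h}(3),
\begin{equation}\label{eq:fat}
h(\phi)\le\kappa(A)<\log b.
\end{equation}
For $\omega$-a.e.\ $z$, consider the conditional law of $S'$ given $G=z$. Let $U(z)\subset\R^d$ be the linear span of the differences of points in its support.

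\begin{lemma}\label{lem:U}
We have $U(z)=\R^d$ for $\omega$-a.e.\ $z$.
\end{lemma}
\begin{proof}
We first show that $U$ is constant. By \eqref{eq:factor}, $G$ is a function of $G\circ\tau$. So the conditional law of $S'$ given $G\circ\tau$ is almost surely carried by the support of its conditional law given $G$. By \eqref{eq:deriv}, $S'$ is the sum of $b^{-1}A(S'\circ\tau)$ and a function of $G\circ\tau$. Hence $AU(z)\subset U(Tz)$ a.e. By ergodicity, $\dim U$ is a.e.\ a constant $e$, and $U(Tz)=AU(z)$.

We may assume $e\ge1$. Embed the Grassmannian in the projective space of $\bigwedge^e\C^d$, on which $A$ acts through $M=\bigwedge^eA$. For $r>0$, let $Z_r$ be the sum of the eigenspaces of $M$ for the eigenvalues of modulus $r$. By the Jordan normal form, for each vector $w\ne0$ there are $r>0$ and $a\ge0$ with $M^nw=n^ar^n(w_n+o(1))$, where the vectors $w_n\in Z_r$ are bounded away from zero. So every recurrent point of $M$ lies in the projectivization of some $Z_r$. By Poincar\'e recurrence, this applies to $U(z)$ for a.e.\ $z$. On $Z_r$ the map $M/r$ is unitary for a suitable Hermitian product. Thus the union of these finitely many disjoint projective subspaces has a metric for which $M$ is an isometry. The distance between $U(z)$ and $U(z')$ is then $T\times T$-invariant. As $\omega$ is mixing, this distance is a.e.\ constant, and by separability the constant is zero. So $U$ is a constant $A$-invariant subspace.

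Suppose $U\ne\R^d$. Let $\pi:\R^d\to\R^d/U$ be the projection and $\bar A$ the induced map. By \eqref{eq:deriv}, $\pi S'=S^\psi$ for the system $(D,\psi)=(\bar A/b,\pi\phi'/b)$, and $D$ has spectral radius less than $1/b$. By the definition of $U$, the variable $\pi S'$ is almost surely a function of $G$. So $h(\phi,\psi)=h(\phi)$. Now \eqref{eq:fat} and Theorem~\ref{thm:growth} give
$$\kappa(A)\ge h(\phi,\psi)\ge h(\psi)+\kappa(A),$$
that is, $h(\psi)=0$. By Lemma~\ref{lem:h}(4), $\pi S'(x,\cdot)$ is a.e.\ constant for a.e.\ $x$. This contradicts Lemma~\ref{lem:slope} for the non-degenerate function $\pi\phi$.
\end{proof}

\subsection{Absolute continuity}
We use the following result on one-dimensional normal currents \cite[Corollary 1.12]{DR}.

\begin{theorem}[De Philippis--Rindler]\label{thm:DR}
Let $\Theta_1,\dots,\Theta_n$ be finite $\R^n$-valued measures on $\R^n$ whose distributional divergences are finite measures, and write $\Theta_a=\vec\Theta_a|\Theta_a|$. Let $\mu$ be a positive Radon measure such that $\mu\ll|\Theta_a|$ for every $a$, and such that $\vec\Theta_1(z),\dots,\vec\Theta_n(z)$ span $\R^n$ for $\mu$-a.e.\ $z$. Then $\mu$ is absolutely continuous with respect to Lebesgue measure.
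\end{theorem}

\begin{proof}[Proof of Theorem A(2)]
Regard $\omega$ as a measure on $\R^{1+d}$. For $\bw\in\varLambda^\#$, let $[\bw]\subset\Sigma$ be the corresponding cylinder, and define
$$e_\bw(z)=\EE\big[(1,S')\mathbf 1_{[\bw]}\ \big|\ G=z\big],\qquad\Theta_\bw=e_\bw\,\omega.$$
The measure $\Theta_\bw$ is finite by \eqref{eq:deriv}. For $f\in C_c^\infty(\R^{1+d})$,
\begin{align*}
\int\nabla f\cdot d\Theta_\bw&=\int_{[\bw]}\int_0^1\frac{d}{dx}f(x,S(x,\bj))\,dx\,d\nu(\bj)\\
&=\int_{[\bw]}\big(f(1,S(1,\bj))-f(0,S(0,\bj))\big)\,d\nu(\bj).
\end{align*}
So the divergence of $\Theta_\bw$ is a finite measure.

Fix a typical $z$. If a linear functional annihilates every $e_\bw(z)$, then it annihilates $(1,S')$ almost surely given $G=z$, because the cylinders generate the Borel sets of $\Sigma$. By Lemma~\ref{lem:U} the functional is zero. Hence the vectors $e_\bw(z)$ span $\R^{1+d}$. So $\omega$ is carried by countably many Borel sets, on each of which some fixed $d+1$ of the vectors $e_\bw$ form a basis. Theorem~\ref{thm:DR} applies to the restriction of $\omega$ to each of these sets.
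\end{proof}

\section{The proof of Theorem B}\label{sec:B}
\begin{proof}
Suppose first that $b|\det A|>1$, so that $s=d$. By Theorem A there is a Borel function $\rho$ such that $\rho(x,\cdot)$ is the density of $m_x$ for all $x$ in a conull set $X_0$. The sets $\Omega_N=\{x\in X_0,\ \rho\circ G\le N\}$ have the required property.

Now let $b|\det A|\le1$, and put $\chi=\chi_{k+1}$ with $k$ as in \eqref{eq:s}. Take the quotient by the generalized eigenspaces of the eigenvalues of modulus less than $e^{-\chi}$. This preserves non-degeneracy, the number $s$ and the inequality $b|\det A|\le1$, and it maps balls into balls of the same radius. So we may assume that $e^{-\chi}$ is the smallest modulus of an eigenvalue.

Let $\pi$ be the quotient map by the generalized eigenspaces of modulus $e^{-\chi}$. Let $\bar A$ be the induced map, $\bar d$ the dimension of the quotient, and $\bar\kappa=\kappa(\bar A)$. By \eqref{eq:s},
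\begin{equation}\label{eq:schi}
\bar\kappa<\log b,\qquad\chi s=\chi\bar d+\log b-\bar\kappa.
\end{equation}
By Theorem A(2) for $\pi\phi$, the measure $\pi m_x$ has a Borel density $\rho(x,\cdot)$ for all $x$ in a conull set $X_0$; if $\bar d=0$ we take $\rho=1$. By Theorem A(1) for $\phi$, we have $j_1=J\circ G$ almost surely.

Fix a small $\eps>0$. Choose $M$ and a compact set $\Gamma\subset X_0\times\Sigma$ with $\PP(\Gamma)>1-\eps$, on which $j_1=J\circ G$ and $\rho(x,\pi S)\le M$. By compactness there is $\delta>0$ such that
\begin{equation}\label{eq:delta}
(x,\bi),(x,\bj)\in\Gamma,\quad|S(x,\bi)-S(x,\bj)|<\delta\quad\Longrightarrow\quad i_1=j_1.
\end{equation}
Let $\Omega_N$ be the set of $\xi\in\Omega$ such that
$$\#\{0\le l<n:\ \tau^l\xi\notin\Gamma\}\le2\eps n\qquad\forall\,n\ge N.$$
By the ergodic theorem, $\bigcup_N\Omega_N$ has full measure.

Put $r_n=e^{-(\chi+\eps)n}$. Let $n\ge N$ be so large that $2r_n\|A^{-l}\|<\delta$ for all $0\le l\le n$. Fix $x$ and $y$, and let $\mathcal Z$ be the set of $\bj$ with $(x,\bj)\in\Omega_N$ and $|S(x,\bj)-y|\le r_n$. The \emph{record} of $\bj\in\mathcal Z$ consists of the set $I=\{0\le l<n:\tau^l(x,\bj)\notin\Gamma\}$ and the symbols $j_{l+1}$, $l\in I$. The number of records is at most $e^{\eta n}$, where $\eta=H(2\eps)+2\eps\log b$.

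The record determines $\bj_n$. Indeed, let $\bi,\bj\in\mathcal Z$ have the same record, and suppose $\bi_l=\bj_l$ with $l<n$. If $l\in I$, then $i_{l+1}=j_{l+1}$ by definition. Otherwise $\tau^l(x,\bi)$ and $\tau^l(x,\bj)$ lie in $\Gamma$ and have the same first coordinate. By \eqref{eq:cocycle}, their values of $S$ differ by at most $2r_n\|A^{-l}\|<\delta$. So $i_{l+1}=j_{l+1}$ by \eqref{eq:delta}.

Fix a record, and let $l$ be the largest integer in $[0,n)\setminus I$. Then $l\ge(1-2\eps)n-1$. All words $\bj\in\mathcal Z$ with this record have the same prefix of length $l$ and satisfy $\tau^l(x,\bj)\in\Gamma$. Moreover $\pi S(\tau^l(x,\bj))$ lies in a fixed translate of the image under $\bar A^{-l}$ of a ball of radius $r_n$. This set has volume $O(r_n^{\bar d}e^{\bar\kappa l})$. As $\rho\le M$ at the points concerned, these words have total measure $O(Mb^{-l}r_n^{\bar d}e^{\bar\kappa l})$. Summing over the records,
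$$\nu(\mathcal Z)\le CM\exp\Big(-n\big[(\chi+\eps)\bar d+(1-2\eps)(\log b-\bar\kappa)-\eta\big]\Big),$$
where $C$ is independent of $x$, $y$ and $n$. By \eqref{eq:schi}, the bracket tends to $\chi s$ as $\eps\to0$. So for $\eps$ small enough it exceeds $(\chi+\eps)t$, and then $\nu(\mathcal Z)\le CMr_n^t$. Since $r_{n+1}/r_n$ is constant, the estimate for all $r>0$ follows.
\end{proof}

\end{document}
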